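\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{palatino}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\capa}{\operatorname{Cap}}

\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Testing multi-parameter potentials on rectangles]{Testing multi-parameter potentials on rectangles, and Carleson measures on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $L^p$ trace inequality for a product of $n$ potential operators can be tested on single rectangles. This holds for every $n$ if $p \ge 2$, and for $n \le 3$ if $1<p<2$. The dyadic case was known for $p=2$ and $n \le 3$. As a consequence we describe the Carleson measures of the Dirichlet space of the polydisc in every dimension.
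\end{abstract}

\maketitle

\section{Introduction}
Let $I_\alpha = I_{\alpha_1} \otimes \cdots \otimes I_{\alpha_n}$ be a product of Riesz potentials on $\R^{d_1} \times \cdots \times \R^{d_n}$, and let $\mu$ be a locally finite measure. We show that the trace inequality $\|I_\alpha f\|_{L^p(\mu)} \lesssim \|f\|_{L^p}$ is equivalent to the $T1$ type condition
\[
\int_R I_\alpha(\chi_R \mu)^{p'}\,dx \lesssim \mu(R),
\]
where $R$ runs through the products of cubes. The number of parameters is arbitrary if $p \ge 2$, and at most three if $1<p<2$. Behind this is a theorem on products of trees, which also describes the Carleson measures of the Dirichlet space of $\D^n$ for all $n$. The precise statements are in Section \ref{sec:def}.

In one parameter the trace inequality was characterized by testing on cubes by Kerman and Sawyer \cite{KS}. The Carleson measures of the Dirichlet space were described using capacity by Stegenga \cite{St}, and using trees by Arcozzi, Rochberg and Sawyer \cite{ARS}. In several parameters single rectangles are usually not enough. Carleson \cite{Ca} showed this for the Hardy space of the bidisc, where the condition of Chang \cite{Ch} involves arbitrary open sets. Counterexamples on products of trees, for weights which are not of product form, are given in \cite{HPV}.

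The Dirichlet space of the bidisc was first treated by Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{AMPS}, who proved a capacitary strong type inequality. Following \cite{AHMV}, Arcozzi, Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite{AMPVZ} found that on a product of two trees with a product weight, testing on rectangles does suffice in $L^2$. This was extended to three trees, and to the tridisc, by Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite{MPVZ}. These proofs rest on a substitute for the maximum principle, which was not available in four or more parameters. The two remaining problems, $n \ge 4$ for $p=2$ and $n \ge 2$ for $p \ne 2$, are discussed together with counterexamples to the natural intermediate steps in \cite{MPVZ, MPV}. To our knowledge both have remained open. We solve the first one, with the sharp constant $4^n$. We solve the second one for all $p$ when $n \le 3$, and for $p>2$ when $n$ is arbitrary. The case $n \ge 4$, $1<p<2$ is not settled here.

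Our plan resembles, and takes its paraproduct language from, Martikainen's representation of bi-parameter singular integrals \cite{Ma}, which builds on the one-parameter methods of \cite{Hy, NTV}. Each parameter gets its own independent random grid, and the operator is replaced by an average of dyadic models. Comparing the sizes of two cubes in each parameter separately then produces full and mixed paraproducts. Random grids and this splitting are also used for the present problem in \cite{MPVZ}. In \cite{Ma} the mixed paraproducts are bounded by the duality of product $H^1$ and BMO. The new step here is that each mixed paraproduct is dominated \emph{pointwise} by a full one. No maximum principle and no induction on $n$ are involved.

The domination comes from the Schur test, with a test function that solves a sublinear equation. The variational treatment of such equations, and the convexity behind it, are familiar from elliptic theory \cite{BO}, and the change of density is in the spirit of Maurey \cite{Mau}. The last step of the proof is a multi-parameter version of an inequality of Maz'ya and Verbitsky \cite{MV}.

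\section{Definitions, strategy and the main results}\label{sec:def}
Throughout, $1<p<\infty$ and $p' = p/(p-1)$. We call the pair $(n,p)$ \emph{admissible} if $p \ge 2$ or $n \le 3$. The constants implicit in $\lesssim$ and $\sim$ depend only on $n$, $p$ and the parameters $d_i, \alpha_i, a_i$ introduced below.

\subsection*{Products of trees}
Let $T_1, \ldots, T_n$ be finite rooted trees, each ordered so that the root is the largest element. Thus the vertices above a given vertex form a chain. The elements of $T = T_1 \times \cdots \times T_n$ are called rectangles, and $R \le S$ means that $R_i \le S_i$ for all $i$. We fix a product weight $w(R) = \prod_i w_i(R_i)$ with $w_i > 0$, and set
\[
Hf(R) = \sum_{S \ge R} w(S)f(S), \qquad \|f\| = \Big(\sum_{R \in T} w(R)|f(R)|^p\Big)^{1/p}.
\]
We often use that if $f \ge 0$, then $Hf(S) \le Hf(R)$ for $S \ge R$.

For $A \subset \{1, \ldots, n\}$ we write $R = (R_A, R_{A^c})$, $T = T_A \times T_{A^c}$ and $w = w_A \otimes w_{A^c}$. The partial operators are
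\[
H_A f(R) = \sum_{S_A \ge R_A} w_A(S_A) f(S_A, R_{A^c}).
\]
Here $H_\emptyset$ is the identity, and $H = H_A H_{A^c}$.

\subsection*{Embedding and testing constants}
A measure on $T$ is a function $\mu \colon T \to [0,\infty)$. We write $\mu[S] = \sum_{R \le S} \mu(R)$. The embedding constant $N(\mu)$ is the least constant in
\[
\sum_{R \in T} \mu(R)|Hf(R)|^p \le N(\mu)\|f\|^p.
\]
It is finite since $T$ is finite. We have $\sum_R \mu(R) g(R) Hf(R) = \sum_S w(S) f(S) (g\mu)[S]$, so by duality it is also the least constant in
\begin{equation}\label{eq:dual}
\sum_{S \in T} w(S)\,(g\mu)[S]^{p'} \le N(\mu)^{p'-1} \sum_{R \in T} g(R)^{p'}\mu(R), \qquad g \ge 0.
\end{equation}
The box constant $B(\mu)$ is the least constant in
\begin{equation}\label{eq:box}
\sum_{R \le S} w(R)\mu[R]^{p'} \le B(\mu)^{p'-1}\mu[S], \qquad S \in T.
\end{equation}
Choosing $g = \chi_{\{R \colon R \le S\}}$ in \eqref{eq:dual} gives $B(\mu) \le N(\mu)$. The capacity of $E \subset T$ is
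\[
\capa(E) = \inf\{\|f\|^p \colon f \ge 0,\ Hf \ge 1 \text{ on } E\}.
\]
Taking the maximum of two competitors shows that $\capa$ is subadditive.

\subsection*{Riesz potentials and Dirichlet spaces}
Let $0<\alpha_i<d_i$. We use the $\ell^\infty$ norm on each $\R^{d_i}$ and set
\[
K_\alpha(x,y) = \prod_{i=1}^n |x_i-y_i|^{\alpha_i-d_i}, \qquad I_\alpha \nu(x) = \int K_\alpha(x,y)\,d\nu(y).
\]
In this setting a rectangle is a product of half-open cubes $R_i \subset \R^{d_i}$.

Let $a \in [0,1)^n$. The space $D_a^h$ consists of the $n$-harmonic functions
\[
f(r_1e^{2\pi i t_1}, \ldots, r_ne^{2\pi i t_n}) = \sum_{k \in \Z^n} c_k \prod_{j=1}^n r_j^{|k_j|}e^{2\pi i k_jt_j}
\]
on $\D^n$ for which $\|f\|_a^2 = \sum_k |c_k|^2\prod_j (1+|k_j|)^{1-a_j}$ is finite. Its holomorphic functions form the subspace $D_a$, and $D_0$ is the Dirichlet space of the polydisc. A measure $\mu$ on $\D^n$ is a Carleson measure for one of these spaces if $\int |f|^2\,d\mu \le C\|f\|_a^2$ on that space. We set
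\[
L_a(z,\zeta) = \prod_{j=1}^n \kappa_{a_j}(|1-z_j\bar\zeta_j|), \qquad \kappa_0(t) = \log\frac{4}{t}, \quad \kappa_s(t) = t^{-s} \ \ (s>0).
\]
For a half-open arc $I \subset \R/\Z$ let $Q(I) = \{re^{2\pi i t} \colon t \in I,\ 1-|I| \le r<1\}$. For a product $R$ of arcs, the Carleson box is $Q(R) = \prod_j Q(R_j)$.

\subsection*{Random dyadic grids and the averaging formula}
In $\R^{d_i}$ we translate each standard dyadic cube $I$ by $\sum_{k \colon 2^{-k}<\ell(I)} 2^{-k}\omega_i^k$, where all the $\omega_i^k$ are independent and uniform on $\{0,1\}^{d_i}$. Let $\mathcal D_\omega$ be the product of these $n$ independent grids, and put
\[
\lambda(R) = \prod_{i=1}^n \ell(R_i)^{\alpha_i-d_i}, \qquad K_\alpha^\omega(x,y) = \sum_{R \in \mathcal D_\omega} \lambda(R)\chi_R(x)\chi_R(y).
\]
On the $j$th circle we rotate the dyadic arcs, including the whole circle, by $\theta_j$, where the $\theta_j$ are independent and uniform on $\R/\Z$. Let $\mathcal D_\theta$ be the product of these grids, and put
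\[
L_a^\theta(z,\zeta) = \sum_{R \in \mathcal D_\theta} \Big(\prod_{j=1}^n |R_j|^{-a_j}\Big)\chi_{Q(R)}(z)\chi_{Q(R)}(\zeta).
\]

\begin{prop}\label{prop:average}
For all $\omega$ and $\theta$ we have
\[
K_\alpha^\omega \lesssim K_\alpha \lesssim \E_\omega K_\alpha^\omega, \qquad L_a^\theta \lesssim L_a \lesssim \E_\theta L_a^\theta.
\]
\end{prop}
\begin{proof}
All the kernels are tensor products and the grids are independent, so we may take $n=1$. A cube containing $x$ and $y$ has side length at least $|x-y|$, and there is at most one such cube of each generation. This gives the first bound. The cubes of side length $\ell$ are shifted uniformly modulo $\ell$. If $\ell \ge 2|x-y|$, the points $x$ and $y$ therefore lie in the same one with probability at least $2^{-d_1}$. Summing over these $\ell$ gives the second bound.

Let $z = re^{2\pi i t}$ and $\zeta = r'e^{2\pi i t'}$. The number $\rho = \max(1-r, 1-r', \operatorname{dist}(t-t',\Z))$ is comparable to $|1-z\bar\zeta|$. Only arcs of length at least $\rho$ contribute to $L_a^\theta(z,\zeta)$, at most one from each generation. The whole circle always contributes, and each generation of length at least $2\rho$ contributes with probability at least $1/2$. The last two bounds follow.
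\end{proof}

\subsection*{Strategy and formulation of the main theorems}
In one parameter everything follows from the inequality $(Hf)^2 \le 2H(f\,Hf)$. We call an expression $H(h\,HF)$ a \emph{full paraproduct}. In $n$ parameters the square of $Hf$ splits into the $2^n$ terms
\[
\Pi_A f = H(H_Af \cdot H_{A^c}f), \qquad A \subset \{1, \ldots, n\}.
\]
If $A$ or $A^c$ is empty, this is a full paraproduct. We call the other terms \emph{mixed paraproducts}. The main work is to replace them by full ones. Let $c_p = 1$ for $p \ge 2$, and $c_p = (p-1)^{-2/p}$ for $p<2$.

\begin{thm}\label{thm:dom}
Let $(n,p)$ be admissible and let $f>0$ on $T$. There are functions $h_A, F_A>0$ with $\|h_A\| \le \|f\|$ and $\|F_A\| \le c_p\|f\|$ such that
\[
(Hf)^2 \le \sum_{A \subset \{1, \ldots, n\}} H(h_A\,HF_A).
\]
\end{thm}

The testing theorem and the capacitary strong type inequality both follow from this.

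\begin{thm}\label{thm:main}
Let $(n,p)$ be admissible. For every measure $\mu$ on $T$,
\[
B(\mu) \le N(\mu) \lesssim B(\mu).
\]
If $p=2$, then $N(\mu) \le 4^nB(\mu)$, and the constant $4^n$ is the best possible.
\end{thm}

\begin{thm}\label{thm:cap}
Let $(n,p)$ be admissible. For every $f \ge 0$ on $T$,
\[
\int_0^\infty \capa(\{Hf>t\})\,t^{p-1}\,dt \lesssim \|f\|^p.
\]
In particular, $N(\mu) \sim \sup_{E \ne \emptyset} \mu(E)/\capa(E)$.
\end{thm}

Averaging over the grids gives the continuous statements.

\begin{cor}\label{cor:riesz}
Let $(n,p)$ be admissible, and let $\mu$ be a locally finite Borel measure on $\R^{d_1} \times \cdots \times \R^{d_n}$. The least constants $N$ and $B$ in
\begin{align*}
\int (I_\alpha f)^p\,d\mu &\le N\int f^p\,dx \qquad \text{for all } f \ge 0,\\
\int_R I_\alpha(\chi_R\mu)^{p'}\,dx &\le B^{p'-1}\mu(R) \qquad \text{for all rectangles } R
\end{align*}
satisfy $N \sim B$.
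\end{cor}

\begin{cor}\label{cor:disc}
Let $n \ge 1$ and $a \in [0,1)^n$. A finite positive Borel measure $\mu$ on $\D^n$ is a Carleson measure for $D_a^h$ if and only if
\begin{equation}\label{eq:disctest}
\int_Q\int_Q L_a(z,\zeta)\,d\mu(z)\,d\mu(\zeta) \le C\mu(Q) \qquad \text{for all Carleson boxes } Q.
\end{equation}
If $a_1+\cdots+a_n<1$, and in particular for the Dirichlet space, the same condition characterizes the Carleson measures for $D_a$.
\end{cor}

Theorem \ref{thm:dom} is proved in Sections \ref{sec:split}--\ref{sec:small}. The remaining sections derive the other results from it.

\section{Splitting into paraproducts}\label{sec:split}
\begin{lem}\label{lem:split}
For $f \ge 0$ we have $(Hf)^2 \le \sum_A \Pi_A f$.
\end{lem}
\begin{proof}
We expand
\[
Hf(R)^2 = \sum_{S, S' \ge R} w(S)w(S')f(S)f(S').
\]
For each $i$ the vertices $S_i$ and $S_i'$ are comparable, since both lie above $R_i$. Let $P_i$ be the smaller one, and let $A = \{i \colon S_i > S_i'\}$. Then $P \ge R$ and
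\[
S = (S_A, P_{A^c}), \quad S_A \ge P_A, \qquad S' = (P_A, S'_{A^c}), \quad S'_{A^c} \ge P_{A^c}.
\]
In particular, $(A,P,S_A,S'_{A^c})$ determines $(S,S')$. Because $w$ is a product weight,
\[
w(S)w(S') = w(P)\,w_A(S_A)\,w_{A^c}(S'_{A^c}).
\]
For fixed $A$ and $P$, the sum over $S_A$ and $S'_{A^c}$ is thus at most $w(P)H_Af(P)H_{A^c}f(P)$. Summing over $P \ge R$ gives $\Pi_Af(R)$.
\end{proof}

We now isolate the property which turns a mixed paraproduct into a full one. By a \emph{majorization} on a product of trees we mean a relation $g \prec F$ between strictly positive functions with the following three properties.
\begin{itemize}
\item[(M1)] For every $g$ there is an $F$ with $g \prec F$ and $\|F\| \le c_p\|g\|$.
\item[(M2)] If $g_j \prec F_j$ and $t_j>0$ for finitely many $j$, then $\sum_j t_jg_j \prec \sum_j t_jF_j$.
\item[(M3)] If $g \prec F$, then $\|g\,Hf/HF\| \le \|f\|$ for all $f \ge 0$.
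\end{itemize}
What matters is that (M2) loses no constant, however many terms there are.

\begin{prop}\label{prop:mixed}
Suppose that $A \ne \emptyset$ and that $(T_A,w_A)$ has a majorization. For every $f>0$ on $T$ there are $h,F>0$ such that
\[
H_Af \cdot H_{A^c}f = h\,HF, \qquad \|h\| \le \|f\|, \qquad \|F\| \le c_p\|f\|.
\]
\end{prop}
\begin{proof}
For each $S_{A^c} \in T_{A^c}$ apply (M1) to the slice $f(\cdot,S_{A^c})$, and call the result $F(\cdot,S_{A^c})$. Summing the $p$th powers of the norms against $w_{A^c}$ gives $\|F\| \le c_p\|f\|$.

Fix $R_{A^c}$. We apply (M2) to the slices with $S_{A^c} \ge R_{A^c}$, with the coefficients $w_{A^c}(S_{A^c})$. This gives
\[
H_{A^c}f(\cdot,R_{A^c}) \prec H_{A^c}F(\cdot,R_{A^c}).
\]
Define
\[
h = \frac{H_{A^c}f \cdot H_Af}{H_AH_{A^c}F} = \frac{H_{A^c}f \cdot H_Af}{HF}.
\]
Property (M3), applied to the function $f(\cdot,R_{A^c})$, says that
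\[
\sum_{R_A} w_A(R_A)h(R_A,R_{A^c})^p \le \sum_{R_A} w_A(R_A)f(R_A,R_{A^c})^p.
\]
It remains to sum this against $w_{A^c}(R_{A^c})$.
\end{proof}

We will verify (M3) by the Schur test, which we recall.
\begin{lem}\label{lem:schur}
Let $\eta$ be a measure on $T$. Suppose that some $\varphi>0$ satisfies
\[
\sum_{R \le S} \eta(R)H\varphi(R)^{p-1} \le \varphi(S)^{p-1}, \qquad S \in T.
\]
Then $N(\eta) \le 1$.
\end{lem}
\begin{proof}
For $f \ge 0$, H\"older's inequality gives $(Hf)^p \le (H\varphi)^{p-1}H(f^p\varphi^{1-p})$. Hence
\[
\sum_R \eta(R)Hf(R)^p \le \sum_S w(S)f(S)^p\varphi(S)^{1-p}\sum_{R \le S}\eta(R)H\varphi(R)^{p-1} \le \|f\|^p. \qedhere
\]
\end{proof}

\section{Mixed paraproducts: $p \ge 2$}\label{sec:large}
In this section $p \ge 2$, and $T$ is a product of any number of trees. We declare that $g \prec F$ if
\begin{equation}\label{eq:rel1}
\sum_{R \le S} w(R)\frac{g(R)^p}{HF(R)} \le F(S)^{p-1}, \qquad S \in T.
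\end{equation}

\begin{prop}\label{prop:large}
This relation is a majorization.
\end{prop}
\begin{proof}
(M1). Let $o$ be the largest element of $T$. We minimize
\[
\Phi(F) = \frac1p\|F\|^p - \sum_R w(R)g(R)^p\log HF(R)
\]
over the functions $F \ge 0$ with $F(o)>0$. Note that $HF>0$ for these functions. We have $\Phi(F) \to \infty$ as $\|F\| \to \infty$. The same happens as $F(o) \to 0$ with $\|F\|$ bounded, because of the term $R=o$. So there is a minimizer $F$. The partial derivative of $\Phi$ with respect to $F(S)$ is
\[
w(S)\Big(F(S)^{p-1} - \sum_{R \le S} w(R)\frac{g(R)^p}{HF(R)}\Big).
\]
It would be negative if $F(S)=0$. Thus $F>0$, all the partial derivatives vanish, and \eqref{eq:rel1} holds with equality. Multiplying by $w(S)F(S)$ and summing over $S$, we get
\[
\|F\|^p = \sum_R w(R)\frac{g(R)^p}{HF(R)}HF(R) = \|g\|^p.
\]

(M2). For $s>1$ the function $\psi_s(u,v) = u^sv^{1-s}$ is convex and homogeneous of degree one on $(0,\infty)^2$. Hence it is subadditive. Since $u^p/v = \psi_{p'}(u,v)^{p-1}$, we may rewrite \eqref{eq:rel1} as
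\[
\Big(\sum_{R \le S} w(R)\,\psi_{p'}\big(g(R),HF(R)\big)^{p-1}\Big)^{1/(p-1)} \le F(S).
\]
As $p-1 \ge 1$, Minkowski's inequality shows that the left side is subadditive in $(g,F)$. It is also homogeneous of degree one, and the right side is linear. This proves (M2).

(M3). Condition \eqref{eq:rel1} is the hypothesis of Lemma \ref{lem:schur} for $\eta = w\,(g/HF)^p$ and $\varphi = F$.
\end{proof}

\section{Mixed paraproducts: $p<2$}\label{sec:small}
For $1<p<2$ the use of Minkowski's inequality above is not valid, and we separate the Schur test function from $F$. We declare that $g \prec F$ if there is a function $M>0$ such that
\begin{equation}\label{eq:rel2}
\sum_{R \le S} w(R)g(R)^pHF(R)^{1-p} \le M(S), \qquad \big(H(M^{p'-1})(S)\big)^{p-1} \le HF(S)
\end{equation}
for all $S$.

\begin{prop}\label{prop:small}
If $1<p<2$ and $T$ is a single tree, this relation is a majorization.
\end{prop}
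\begin{proof}
(M1). Let $\beta = p(2-p) = 1-(p-1)^2$, so that $0<\beta<1$. The functional
\[
\frac1p\|\varphi\|^p - \frac1\beta\sum_R w(R)g(R)^pH\varphi(R)^\beta, \qquad \varphi \ge 0,
\]
is continuous and tends to infinity with $\|\varphi\|$. Let $\varphi$ be a minimizer and put $V = H\varphi$. If $\varphi(S)$ were zero, increasing it to a small $t$ would increase the first term by $O(t^p)$ and decrease the second by at least a multiple of $t$. So $\varphi>0$, and differentiation gives
\begin{equation}\label{eq:EL}
\varphi(S)^{p-1} = \sum_{R \le S} w(R)g(R)^pV(R)^{\beta-1}.
\end{equation}
We choose $M = \varphi^{p-1}$ and $F = \varphi V^{p-2}$. For $S \ge R$ we have $V(S)^{p-2} \ge V(R)^{p-2}$, and therefore $HF \ge V^{p-1}$. Since $M^{p'-1} = \varphi$, this is the second inequality in \eqref{eq:rel2}. It also gives $(HF)^{1-p} \le V^{\beta-1}$, so the first one follows from \eqref{eq:EL}.

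Using \eqref{eq:EL} again,
\[
\|F\|^p = \sum_S w(S)\varphi(S)^pV(S)^{-\beta} = \sum_R w(R)g(R)^pV(R)^{\beta-1}H(\varphi V^{-\beta})(R).
\]
Let $\hat S$ be the parent of $S$, with the convention that $V(\hat S)=0$ at the root. Then $w(S)\varphi(S) = V(S)-V(\hat S)$. The vertices above $R$ form a chain, so
\begin{equation}\label{eq:chain}
H(\varphi V^{-\beta})(R) \le \sum_{S \ge R}\int_{V(\hat S)}^{V(S)} t^{-\beta}\,dt = \frac{V(R)^{1-\beta}}{1-\beta}.
\end{equation}
Thus $\|F\|^p \le (p-1)^{-2}\|g\|^p$.

(M2). Let $M_j$ correspond to $g_j \prec F_j$, and take $M = \sum_j t_jM_j$. The first inequality in \eqref{eq:rel2} is preserved because $\psi_p(u,v) = u^pv^{1-p}$ is subadditive and homogeneous. The left side of the second inequality is a weighted $\ell^{p'-1}$ norm of $M$, and $p'-1>1$. So it is preserved by Minkowski's inequality.

(M3). Let $\eta = w\,(g/HF)^p$ and $\varphi = M^{p'-1}$. By \eqref{eq:rel2} we have $(H\varphi)^{p-1} \le HF$, and then
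\[
\sum_{R \le S}\eta(R)H\varphi(R)^{p-1} \le M(S) = \varphi(S)^{p-1}.
\]
Lemma \ref{lem:schur} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
By Lemma \ref{lem:split} it suffices to write each product $H_Af \cdot H_{A^c}f$ as $h_A\,HF_A$ with the stated bounds. The product is symmetric in $A$ and $A^c$, so we may assume that $\#A \le n/2$. If $A = \emptyset$, take $h_A = F_A = f$. Otherwise $T_A$ has a majorization. For $p \ge 2$ this is Proposition \ref{prop:large}. For $p<2$ we have $n \le 3$, so $T_A$ is a single tree and Proposition \ref{prop:small} applies. Now use Proposition \ref{prop:mixed}.
\end{proof}

\begin{rem}
The restriction $n \le 3$ for $p<2$ comes only from \eqref{eq:chain}. A majorization on products of at most $k$ trees would give Theorems \ref{thm:dom}--\ref{thm:cap} for $n \le 2k+1$.
\end{rem}

Except when computing the sharp constant, we use the theorem in the following form. With $h = \sum_A h_A$ and $F = \sum_A F_A$,
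\begin{equation}\label{eq:one}
(Hf)^2 \le H(h\,HF), \qquad \|h\|+\|F\| \lesssim \|f\|.
\end{equation}

\section{Testing on rectangles}
Given a measure $\mu$ on $T$, we define a new measure by
\[
\mu^\sharp(R) = w(R)\mu[R]^{p'}.
\]
Its embedding constant controls the full paraproducts. Indeed, for $h,F \ge 0$ H\"older's inequality gives
\begin{equation}\label{eq:full}
\begin{split}
\sum_R \mu(R)H\big(h(HF)^{p-1}\big)(R) &= \sum_S w(S)\mu[S]h(S)HF(S)^{p-1} \\
&\le \|h\|\Big(\sum_S \mu^\sharp(S)HF(S)^p\Big)^{1/p'} \\
&\le N(\mu^\sharp)^{1/p'}\|h\|\,\|F\|^{p-1}.
\end{split}
\end{equation}

\begin{prop}\label{prop:MV}
Let $(n,p)$ be admissible. There is a constant $C_0 = C_0(n,p)$ such that every measure $\mu$ on $T$ satisfies
\[
N(\mu) \le C_0N(\mu^\sharp)^{1/p'}.
\]
If $p=2$, one can take $C_0 = 2^n$.
\end{prop}
\begin{proof}
It is enough to test the embedding on functions $f>0$. For $p=2$, we apply \eqref{eq:full} to each of the $2^n$ terms in Theorem \ref{thm:dom}.

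Let $p \ne 2$ and $\|f\|=1$. Take $h$ and $F$ from \eqref{eq:one}, and set $V = HF$ and $W = H(hV^{p-1})$. If $p<2$, the monotonicity of $V$ gives
\[
(Hf)^2 \le H(hV) \le V^{2-p}W.
\]
If $p>2$, H\"older's inequality gives
\[
(Hf)^2 \le H(hV) \le W^{1/(p-1)}(Hh)^{(p-2)/(p-1)}.
\]
With $\gamma = \min(p,p')/2 \in (0,1)$, both cases yield
\[
(Hf)^p \le W^\gamma\,\big(H(h+F)\big)^{p(1-\gamma)}.
\]
We sum against $\mu$ and use H\"older's inequality and \eqref{eq:full}. This shows that
\[
N(\mu) \lesssim N(\mu^\sharp)^{\gamma/p'}N(\mu)^{1-\gamma}.
\]
The claim follows since $N(\mu)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B = B(\mu)$. The box condition \eqref{eq:box} says that $\mu^\sharp[S] \le B^{p'-1}\mu[S]$ for all $S$. Hence, pointwise on $T$,
\[
(\mu^\sharp)^\sharp \le B^{(p'-1)p'}\mu^\sharp.
\]
Proposition \ref{prop:MV} for the measure $\mu^\sharp$ now gives
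\[
N(\mu^\sharp) \le C_0N\big((\mu^\sharp)^\sharp\big)^{1/p'} \le C_0B^{p'-1}N(\mu^\sharp)^{1/p'},
\]
so that $N(\mu^\sharp) \le C_0^pB^{p'}$. A second application, to $\mu$ itself, gives $N(\mu) \le C_0^pB$. For $p=2$ we have $C_0^p = 4^n$.

To see that $4^n$ is sharp we use the extremizers of Hardy's inequality. Let $T_1 = \{1, \ldots, L\}$ be the chain with root $1$, and let $w_1=1$. For $m \ge 1$, define $\mu_1$ by $\mu_1[k] = 1/(k+m)$. Since $\sum_{j=k}^\infty (j+m)^{-2} \le 1/(k+m-1)$, we have $B(\mu_1) \le 1+1/m$. The function $f(k) = k^{-1/2}$ satisfies $Hf(k) \ge 2\sqrt k-2$ and $\|f\|^2 \le 1+\log L$, while $\mu_1(k) \ge (k+m+1)^{-2}$. Thus $\liminf_{L \to \infty}N(\mu_1) \ge 4$ for each fixed $m$. The product $\mu$ of $n$ copies of $\mu_1$ has $B(\mu) \le B(\mu_1)^n$ and $N(\mu) \ge N(\mu_1)^n$. Let $L \to \infty$ and then $m \to \infty$.
\end{proof}

\begin{rem}
Testing \eqref{eq:dual} on indicators of unions of boxes, or of arbitrary sets, gives conditions between the box condition and the embedding. In particular, the Carleson and hereditary Carleson conditions of \cite{AMPVZ, MPVZ} are equivalent to both, in every dimension.
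\end{rem}

\section{Capacities}
\begin{proof}[Proof of Theorem \ref{thm:cap}]
Let $\Gamma$ be the least constant in the asserted inequality. It is finite because $T$ is finite. By monotonicity and a limiting argument it is enough to consider $f>0$. Normalize $\|f\|=1$, take $h$ and $F$ from \eqref{eq:one}, and put $V = HF$.

Fix $\Lambda>0$. Suppose that $Hf(R)>t$ and $V(R) \le \Lambda t$. Then $V(S) \le \Lambda t$ for all $S \ge R$, and so
\[
t^2 < H(hV)(R) = H\big(hV\chi_{\{V \le \Lambda t\}}\big)(R).
\]
By the definition and the subadditivity of capacity,
\[
\capa(\{Hf>t\}) \le t^{-2p}\sum_{S \colon V(S) \le \Lambda t} w(S)h(S)^pV(S)^p + \capa(\{V>\Lambda t\}).
\]
Integration against $t^{p-1}\,dt$ gives
\[
\int_0^\infty \capa(\{Hf>t\})\,t^{p-1}\,dt \le \frac{\Lambda^p}{p}\|h\|^p + \Lambda^{-p}\,\Gamma\|F\|^p.
\]
Therefore $\Gamma \le C\Lambda^p + C\Lambda^{-p}\Gamma$ with $C = C(n,p)$. Choosing $\Lambda^p = 2C$ bounds $\Gamma$.

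The inequality $\mu(E) \le N(\mu)\capa(E)$ is immediate from the definitions. The converse estimate follows from the first part and the identity $\sum_R \mu(R)Hf(R)^p = p\int_0^\infty \mu(\{Hf>t\})t^{p-1}\,dt$.
\end{proof}

\section{Riesz potentials}
We first put Theorem \ref{thm:main} in a form which covers both kinds of grids.

\begin{lem}\label{lem:nested}
Let $(n,p)$ be admissible. For each $i$ let $\mathcal F_i$ be a countable family of non-empty measurable subsets of a space $X_i$, any two of which are disjoint or nested. Let $\mathcal F$ be the family of their products, $w$ a positive product weight on $\mathcal F$, and $\mu$ a measure on $\prod_i X_i$ which is finite on the sets of $\mathcal F$. If
\[
\sum_{R \in \mathcal F,\ R \subset S} w(R)\mu(R)^{p'} \le B^{p'-1}\mu(S), \qquad S \in \mathcal F,
\]
then every $g \ge 0$ satisfies
\[
\sum_{R \in \mathcal F} w(R)\Big(\int_R g\,d\mu\Big)^{p'} \lesssim B^{p'-1}\int g^{p'}\,d\mu.
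\]
\end{lem}
\begin{proof}
By monotone convergence we may assume that each $\mathcal F_i$ is finite. The maximal elements of $\mathcal F$ are disjoint, so we may also assume that there is only one. Then each $\mathcal F_i$ is a rooted tree under inclusion. Let $E_R$ be the set of points for which $R$ is the smallest element of $\mathcal F$ containing them. Put $\tilde\mu(R) = \mu(E_R)$, and let $\tilde g(R)$ be the $\mu$-average of $g$ over $E_R$, or zero if $\mu(E_R)=0$. Then $\tilde\mu[R] = \mu(R)$ and $(\tilde g\tilde\mu)[R] = \int_R g\,d\mu$, and $\sum_R \tilde g(R)^{p'}\tilde\mu(R) \le \int g^{p'}\,d\mu$ by Jensen's inequality. Apply Theorem \ref{thm:main} in the form \eqref{eq:dual}.
\end{proof}

We also need Wolff's inequality \cite{HW} in several parameters. We use the following dyadic estimate from \cite[Proposition 2.2]{COV}. If $1<s<\infty$ and the numbers $b_I \ge 0$ are indexed by the cubes of a dyadic grid, then
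\begin{equation}\label{eq:COV}
\int\Big(\sum_I b_I\chi_I\Big)^s dx \le C_s\sum_I b_I|I|\Big(\frac{1}{|I|}\sum_{J \subset I}b_J|J|\Big)^{s-1}.
\end{equation}
For $R \in \mathcal D_\omega$ let $w(R) = \lambda(R)^{p'}|R|$. This is a product weight.

\begin{lem}\label{lem:wolff}
For every $\omega$ and every locally finite measure $\nu$,
\[
\int\Big(\sum_{R \in \mathcal D_\omega}\lambda(R)\nu(R)\chi_R\Big)^{p'}dx \lesssim \sum_{R \in \mathcal D_\omega} w(R)\nu(R)^{p'}.
\]
\end{lem}
\begin{proof}
If $n=1$, apply \eqref{eq:COV} with $s = p'$ and $b_I = \lambda(I)\nu(I)$, noting that
\[
\sum_{J \subset I}b_J|J| = \sum_{J \subset I}\ell(J)^{\alpha_1}\nu(J) \lesssim \ell(I)^{\alpha_1}\nu(I) = b_I|I|.
\]
For $n>1$ write $R = R_1 \times R'$ and $x = (x_1,x')$. By monotone convergence we may restrict $R'$ to a finite family on the left side. For fixed $x'$, apply the case $n=1$ to the measure $E \mapsto \sum_{R'}\lambda(R')\chi_{R'}(x')\nu(E \times R')$. Then integrate in $x'$, and for each $R_1$ apply the case of $n-1$ parameters to the measure $E' \mapsto \nu(R_1 \times E')$.
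\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:riesz}]
By duality, $N$ is the least constant in
\begin{equation}\label{eq:rieszdual}
\int I_\alpha(g\mu)^{p'}\,dx \le N^{p'-1}\int g^{p'}\,d\mu, \qquad g \ge 0.
\end{equation}
Hence $B \le N$. Conversely, fix $\omega$ and $S \in \mathcal D_\omega$. Using $\ell^1 \subset \ell^{p'}$ and $K_\alpha^\omega \lesssim K_\alpha$, we get
\begin{align*}
\sum_{R \in \mathcal D_\omega,\ R \subset S}w(R)\mu(R)^{p'} &\le \int_S\Big(\sum_{R \in \mathcal D_\omega,\ R \subset S}\lambda(R)\mu(R)\chi_R\Big)^{p'}dx \\
&\lesssim \int_S I_\alpha(\chi_S\mu)^{p'}\,dx \le B^{p'-1}\mu(S).
\end{align*}
So Lemma \ref{lem:nested} applies in every grid. By Proposition \ref{prop:average}, Jensen's inequality and Lemma \ref{lem:wolff},
\[
\int I_\alpha(g\mu)^{p'}\,dx \lesssim \E_\omega\sum_{R \in \mathcal D_\omega}w(R)\Big(\int_R g\,d\mu\Big)^{p'} \lesssim B^{p'-1}\int g^{p'}\,d\mu.
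\]
This is \eqref{eq:rieszdual} with $N \lesssim B$.
\end{proof}

\section{Dirichlet spaces on the polydisc}
Here $p=2$, so every $n$ is admissible. The reduction to a positive kernel is the usual one, as in \cite{AMPS, MPVZ}.

\begin{proof}[Proof of Corollary \ref{cor:disc}]
For $u \in \D$ let $k_s(u) = (1-u)^{-s}$ if $0<s<1$, and let $k_0(u) = c+\log\frac{1}{1-u}$ with a large constant $c$. The $m$th Taylor coefficient of $k_s$ is positive and comparable to $(1+m)^{s-1}$. After passing to equivalent norms, the reproducing kernels of $D_a^h$ and $D_a$ are therefore
\[
\prod_{j=1}^n \operatorname{Re}k_{a_j}(z_j\bar\zeta_j) \qquad \text{and} \qquad \prod_{j=1}^n k_{a_j}(z_j\bar\zeta_j).
\]
We have $|k_s(u)| \sim \kappa_s(|1-u|)$. Moreover, $|\arg k_s| \le s\pi/2$ for $s>0$, and $|\arg k_0|$ is uniformly as small as we like if $c$ is large. So the first kernel is comparable to $L_a$. If $\sum_j a_j<1$, we can choose $c$ so that the argument of the second kernel stays away from $\pm\pi/2$. Its real part is then also comparable to $L_a$.

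Let $k$ be either kernel, and let $g$ be bounded and compactly supported in $\D^n$. The squared norm of the functional $f \mapsto \int f\bar g\,d\mu$ is
\[
\iint k(z,\zeta)g(\zeta)\overline{g(z)}\,d\mu(\zeta)\,d\mu(z).
\]
Thus $\mu$ is a Carleson measure exactly when this is at most $C\int|g|^2\,d\mu$. Splitting $g$ into four non-negative functions, we see that it suffices to consider $g \ge 0$, and then only $\operatorname{Re}k$ contributes. By monotone convergence, in both cases $\mu$ is a Carleson measure if and only if
\begin{equation}\label{eq:form}
\iint L_a(z,\zeta)g(z)g(\zeta)\,d\mu(z)\,d\mu(\zeta) \le C\int g^2\,d\mu, \qquad g \ge 0.
\end{equation}

Taking $g = \chi_Q$ gives \eqref{eq:disctest}. Conversely, assume \eqref{eq:disctest} with the constant $C$, and let $w(R) = \prod_j|R_j|^{-a_j}$. For $S \in \mathcal D_\theta$, Proposition \ref{prop:average} gives
\[
\sum_{R \in \mathcal D_\theta,\ R \subset S}w(R)\mu(Q(R))^2 \le \int_{Q(S)}\int_{Q(S)}L_a^\theta\,d\mu\,d\mu \lesssim C\mu(Q(S)).
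\]
The boxes over the arcs of one grid are nested or disjoint in the same way as the arcs, so Lemma \ref{lem:nested} applies to them. Using Proposition \ref{prop:average} once more, we bound the left side of \eqref{eq:form} by a constant times
\[
\E_\theta\sum_{R \in \mathcal D_\theta}w(R)\Big(\int_{Q(R)}g\,d\mu\Big)^2 \lesssim C\int g^2\,d\mu. \qedhere
\]
\end{proof}

\begin{rem}
In the holomorphic case the assumption $\sum_j a_j<1$ cannot be relaxed to $\sum_j a_j \le 1$. Suppose that all $a_j$ are positive and $\sum_j a_j=1$. Let $\mu_r$ be normalized length on the circle $\{(z, \ldots, z) \colon |z|=r\}$. On this circle the kernel of $D_a$ equals $(1-z\bar\zeta)^{-1}$, whose Fourier coefficients are at most one. So the measures $\mu_r$ are Carleson measures for $D_a$ uniformly in $r$. However, the left side of \eqref{eq:disctest} for $Q = \D^n$ grows like $\log\frac{1}{1-r}$.
\end{rem}

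\end{document}
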